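\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sk}{Skew}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\GKdim}{GKdim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}
\title[Nil Lie algebras in characteristic zero]{Structure and growth of finitely generated nil Lie algebras in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

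\begin{abstract}
The Grigorchuk group has analogues of linear or almost linear growth among Lie algebras of positive characteristic and among Lie superalgebras of any characteristic. For Lie algebras of characteristic zero, Martinez and Zelmanov excluded examples of finite width.

We show that in characteristic zero every finitely generated just infinite nil Lie algebra comes from an associative algebra. Namely, it has an ideal of finite codimension which is a central quotient of the derived algebra of the skew elements of a Jacobson radical algebra with involution. No grading, identity or restriction on growth is assumed.

Our structure theorem has two consequences. First, a finitely generated nil Lie algebra of characteristic zero is either nilpotent or of at least quadratic growth. If only the commutators in the generators are $\ad$-nilpotent, then the algebra is either nilpotent or of Gelfand--Kirillov dimension at least 2, and this bound is attained. Second, a nonzero finitely generated nil Lie algebra of characteristic zero is never perfect. In particular, it cannot be simple.
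\end{abstract}
\maketitle

\section{Introduction: Nil Lie algebras and their growth}

\subsection{Examples coming from associative algebras}
A Lie algebra is {\it nil} if all operators $\ad x$ are nilpotent. Golod's associative nil algebras~\cite{Golod} give finitely generated infinite dimensional nil Lie algebras over every field. Over countable fields, there are such associative algebras of polynomial growth~\cite{LS}, and even of Gelfand--Kirillov dimension at most 3~\cite{LSY}. Greenfeld and Zelmanov used associative algebras to obtain nil Lie algebras of oscillating growth~\cite{GrZe}. On the other hand, a finitely generated associative nil algebra of less than quadratic growth is nilpotent, by the theorems of Bergman and of Small, Stafford and Warfield~\cite{KL,SSW}.

\subsection{Fractal Lie algebras and superalgebras}
A second source of examples is modelled on the groups of Grigorchuk~\cite{Gr} and Gupta--Sidki~\cite{GS}. In positive characteristic, nil Lie algebras of this kind were found by Petrogradsky~\cite{Pe06} and by Shestakov and Zelmanov~\cite{ShZe}. They can be smaller than any associative example: their growth can be quasi-linear~\cite{Pe20}.

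For Lie superalgebras, similar constructions work in characteristic zero as well~\cite{Pe16}. Our starting point is the superalgebra $\mathbf R$ of de Morais Costa and Petrogradsky~\cite{CP}. It is 2-generated, just infinite and of linear growth, and its even and odd elements are $\ad$-nilpotent.

\subsection{Lie algebras of characteristic zero}
Here one has the following obstruction.

\begin{Theorem}[Martinez and Zelmanov~\cite{MZ99}]\label{TMZ}
A Lie algebra of characteristic zero is locally nilpotent if it is graded by an abelian group, its components have bounded dimensions, and its homogeneous elements are $\ad$-nilpotent.
\end{Theorem}

This leaves room for examples whose components grow, however slowly, and it says nothing about algebras without a grading. As noted in~\cite{GrZe}, the constructions given there do not approach linear growth. So one asks whether characteristic zero admits fractal nil Lie algebras of small growth, or any just infinite nil Lie algebras that are not of associative origin. We prove that there are no infinite dimensional examples below quadratic growth, and that all just infinite examples are of associative origin.

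\subsection{Simple algebras and Jordan methods}
Simple associative nil algebras exist~\cite{Sm}, and they yield simple nil Lie algebras. By Nakayama's lemma, a simple associative nil algebra is not finitely generated. This argument does not apply to Lie algebras, because their multiplication algebras need not be radical. We obtain the Lie analogue in characteristic zero.

The study of $\ad$-nilpotent elements through Jordan systems goes back to Benkart~\cite{Be} and Zelmanov. The closest structural predecessor of our result is Zelmanov's classification of simple Lie algebras with a finite grading~\cite{Ze84}. In our setting there is no such grading and there are no $\mathfrak{sl}_2$-triples. Instead, we use nillity to produce many commuting inner ideals, which take the place of orthogonal idempotents.

\section{Basic definitions: inner ideals, Jordan algebras, growth}\label{Sdef}

The ground field $K$ has characteristic zero. For a finitely generated algebra $L$, let $\gamma_L(n)$ be the dimension of the span of the products of at most $n$ generators, and let $\GKdim L=\limsup_n \ln\gamma_L(n)/\ln n$. The growth is {\it at least quadratic} if $\gamma_L(n)\ge\varepsilon n^2$ for some $\varepsilon>0$. For an associative algebra $A$, we denote by $A^1$ its unital hull. If $A$ has an involution, $\Sk A$ is the Lie algebra of its skew elements.

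Let $L$ be a Lie algebra. We write $\hat x=\ad x$ and $U_x=\hat x^2$. The algebra is {\it nondegenerate} if $U_x\ne0$ for all $x\ne 0$. It is {\it strongly prime} if it is prime and nondegenerate. An element $x$ is a {\it Jordan element} if $\hat x^3=0$.

By an {\it inner ideal} we always mean an abelian one, that is, a subspace $X$ with $[X,X]=0$ and $[X,[X,L]]\subset X$. Its elements are Jordan. Put $\Ker X=\{z\in L\mid U_xz=0\text{ for all }x\in X\}$.

We use the following known facts; a general reference is~\cite{FL}.

\smallskip
(J1) \cite{Be,FGG} Let $x$ be a Jordan element. Then $B(x)=U_xL$ is an inner ideal, and $U_{U_xz}=U_xU_zU_x$ for all $z\in L$. Hence $U_xY$ is an inner ideal for every inner ideal $Y$.

\smallskip
(J2) \cite{FGGN} For an inner ideal $X$, the pair $(X,L/\Ker X)$ is a Jordan pair. In particular, for $z\in L$ the product $x\bullet x'=\frac12[[x,z],x']$ turns $X$ into a Jordan algebra $X^{(z)}$. Its quadratic operators are $\frac14U_xU_z$, and its powers satisfy
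$$U_{x^n}U_zU_x=U_xU_zU_{x^n}=4U_{x^{n+1}}.$$
We call $X$ {\it nil} if all algebras $X^{(z)}$ are nil. In a nil Lie algebra every inner ideal is nil.

\smallskip
(J3) \cite{FGG} For a Jordan element $x$, the space $L_x=L/\ker U_x$ with the product induced by $\frac12[[z,x],w]$ is a Jordan algebra. The quadratic operator of $\bar z$ is induced by $\frac14U_zU_x$. For $u\in L$, the homotope of $L_x$ at $\bar u$ is isomorphic to $B(x)^{(u)}$. By (J1), the rule $U_xz\mapsto\bar z$ maps $B(x)^{(u)}$ homomorphically onto $L_{U_xu}$. If $u$ is Jordan, this map factors through the image of $B(x)$ in $L_u$.

\smallskip
(J4) \cite{GG,FL} Let $L$ be strongly prime and $x,y\ne0$. Then $[x,[y,L]]\ne0$. Every nonzero ideal $I$ is strongly prime and satisfies $U_xI\ne0$. If $x$ is Jordan, then $L_x$ is strongly prime.

\smallskip
(J5) Let $J\ne 0$ be a strongly prime Jordan algebra with quadratic operators $P_a$. Then $P_aP_JP_bJ\ne0$ for nonzero $a,b$~\cite{ACLM}. If $J$ is PI, its centre is a nonzero domain, so $J$ is not nil. Otherwise $H(R)\subset J\subset H(Q(R))$ for a $*$-prime associative algebra $R$. Here $H$ denotes the symmetric elements and $Q(R)$ the symmetric Martindale quotient algebra~\cite{Ze83,McZ}.

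\section{Main results: structure and growth of nil Lie algebras}\label{Smain}

\begin{Theorem}\label{Tstr}
Let $L\ne0$ be a strongly prime Lie algebra of characteristic zero, generated by nonzero elements $c_1,\dots,c_m$, each of which lies in a nil inner ideal. Then there is an associative algebra $A$ with involution, generated by $m$ skew elements with zero squares, such that the Lie algebra $F$ generated by these elements has the following properties.
\begin{enumerate}
\item $L\cong F/Z$, where $Z$ is central in $A$.
\item There is a Jacobson radical ideal $T=T^*$ of $A$ such that $[\Sk T,\Sk T]$ is contained in $F$ and is not contained in $Z$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{Tgap}
Let $L$ be a finitely generated Lie algebra of characteristic zero which is not nilpotent.
\begin{enumerate}
\item If $L$ is nil, then its growth is at least quadratic.
\item If all commutators in a finite generating set, including the generators, are $\ad$-nilpotent, then $\GKdim L\ge2$.
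\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{Tnak}
Let $L\ne0$ be a finitely generated nil Lie algebra of characteristic zero. Then $[L,L]\ne L$. In particular, $L$ is not simple.
\end{Theorem}

\begin{Corollary}\label{Cji}
Let $L$ be a finitely generated just infinite nil Lie algebra of characteristic zero. Then $L$ is residually nilpotent. It has an ideal of finite codimension which is a central quotient of $[\Sk T,\Sk T]$, where $T$ is a Jacobson radical associative algebra with involution.
\end{Corollary}

For finitely generated $\N$-graded algebras, Theorem~\ref{Tgap} allows us to replace the bound $\dim L_n\le d$ in Theorem~\ref{TMZ} by $\dim L_n\le dn^{\theta}$ with any $\theta<1$. The value $\theta=1$ is not allowed (Remark~\ref{Rsharp}).

Applying Theorem~\ref{Tgap} to subalgebras generated by homogeneous even elements, we also see that examples like $\mathbf R$ owe their existence to the odd part.

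\begin{Corollary}
Let $L$ be a finitely generated Lie superalgebra of characteristic zero graded by an abelian group. Suppose that its homogeneous even elements are $\ad$-nilpotent and $\GKdim L<2$. Then $L_{\bar0}$ is locally nilpotent.
\end{Corollary}

In Sections~\ref{Scomm} and~\ref{Sshrink} we produce commuting inner ideals. The algebra $A$ is constructed in Section~\ref{Shull}, and the ideal $T$ in Sections~\ref{Sorth} and~\ref{Sideal}. The remaining results are derived in Section~\ref{Sappl}.

\section{Commuting inner ideals}\label{Scomm}

In Sections~\ref{Scomm}--\ref{Sideal}, $L$ is as in Theorem~\ref{Tstr}. Let $G$ be the group generated by the automorphisms $\exp(\lambda\hat c_i)$, $\lambda\in K$. Its linear span is the unital algebra $\M$ generated by $\ad L$.

For inner ideals we write $X\sim Y$ if $Y\not\subset\Ker X$. A Jordan element $q$ {\it sees} $Y$ if $U_qY\neq0$.

\begin{Lemma}\label{Lsee}
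Let $X,Y$ be nonzero inner ideals and $q,q_j$ nonzero Jordan elements.
\begin{enumerate}
\item The relation $\sim$ is symmetric, and $X\sim U_qY$ if and only if $U_qX\sim Y$.
\item If $y\in Y$ and $U_qy\ne0$, then $q$ sees $B(y)$ and $B(q)\not\subset\Ker Y$.
\item The element $q$ sees $gY$ for some $g\in G$.
\item If $q_1,\dots,q_r$ see $Y$ and $w\notin\Ker Y$, then there is $y\in Y$ with $U_{q_j}U_yw\ne0$ for all $j$.
\end{enumerate}
\end{Lemma}
\begin{proof}
If $U_qy\neq0$, then $U_qU_yU_q\ne0$ by (J1) and nondegeneracy. Similarly, for $x\in X$, the inequality $U_xU_qy\ne0$ implies $U_xU_qU_yU_qU_x\ne0$. This gives (i) and (ii). Claim (iii) follows from (J4), because $GY$ spans an ideal.

Since $K$ is infinite, in (iv) it suffices to treat one element $q$. By (ii) and (J1), we may replace $q$ by an element of $B(q)$ outside $\Ker Y$. Choose $y_0\in Y$ such that the images $a,b$ of $q,w$ in $J=L_{y_0}$ are nonzero. Put $\{u,b,v\}=(P_{u+v}-P_u-P_v)b$. The Jordan identity
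$$2P_uP_bv=\{\{u,b,v\},b,u\}-\{v,b,P_ub\}$$
shows that $P_JP_bJ$ lies in the span of $P_Jb$. By (J5), $P_aP_{\bar z}b\ne0$ for some $z\in L$. Take $y=U_{y_0}z$.
\end{proof}

\begin{Lemma}\label{LnoPI}
For a nonzero Jordan element $u$, the algebra $L_u$ is not PI.
\end{Lemma}
\begin{proof}
Replacing $u$ by a conjugate, we may assume that $v=U_{c_1}u\ne0$. By (J3), $L_v$ is nil, and it is PI if $L_u$ is. This contradicts (J4) and (J5).
\end{proof}

\begin{Lemma}\label{Lcent}
Let $x,y$ be commuting Jordan elements with $U_xU_y=0$. Then $U_x\hat y=0$, that is, $y$ centralizes $B(x)$.
\end{Lemma}
\begin{proof}
Let $x\ne0$. The operator $\hat y$ induces a derivation $d$ of $J=L_x$ with $d^2=0$. We have to show that $d=0$. By Lemma~\ref{LnoPI} and (J5), $H(R)\subset J\subset H(Q(R))$, and we compute in $Q(R)$.

Take $a,b\in J$ and put $j=da$, $i=db$, $e=ij$. Applying $d^2$ to Jordan products, we see that any two elements of $dJ$ anticommute. So $i^2=0$ and $e^*=ji=-e$. The equality $d^2(aba)=0$ gives
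\begin{equation}\label{jbj}
jbj=-(jia+aij)=ea-ae=-d(aia).
\end{equation}
Thus $jJj\subset dJ$, and $ijzj+jzji=0$ for $z\in J$. Multiplying by $i$ on the left, we get $eJe=0$. Hence $ete=-et^*e$ for $t\in R$.

Suppose that $e\ne0$. Let $I\ne0$ be a $*$-ideal of $R$ with $Ie+eI\subset R$. Taking $t=t_1et_2$ with $t_1,t_2\in I$, we obtain $et_1et_2e=et_2et_1e$. Choose $t,t'\in I$ with $e_1=tet'\ne0$. Then $e_1R$ is a PI algebra.

The elements $h\in R$ such that $hR$ is PI form an ideal~\cite{Mo}, which is $*$-invariant. This ideal is nonzero and $R$ is semiprime, so it contains a symmetric element $h\ne0$. Generalized identities pass from $R$ to $Q(R)$~\cite{BMM}. Therefore the homotope of $J$ at $h$ is PI. By (J3), this contradicts Lemma~\ref{LnoPI}.

So $e=0$ for all $a,b$. By~\eqref{jbj}, $jJj=0$, and $j=0$.
\end{proof}

\begin{Corollary}\label{Cjoin}
Let $D$ be a sum of pairwise commuting inner ideals. Then $(\ad D)^3=0$. Moreover, $D$ lies in an inner ideal $P$. If $D$ is centralized by a subalgebra $Q$ generated by inner ideals, then $P$ can be chosen to be centralized by $Q$.
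\end{Corollary}
\begin{proof}
Let $x,y,z$ belong to three of the summands, not necessarily distinct. Then $\hat x^2\hat y=\hat y^2\hat x=0$, so $x+y$ is Jordan. Also $U_{x+y}U_z=0$. By Lemma~\ref{Lcent}, $2\hat x\hat y\hat z=U_{x+y}\hat z=0$.

Enlarge the given family to a maximal family of pairwise commuting inner ideals centralized by $Q$, and let $P$ be its sum. Let $p\in P$, and let $Y$ be one of the inner ideals generating $Q$. We have $(\ad(P+Y))^3=0$, so $B(p)$ commutes with $P+Y$. By maximality, $B(p)\subset P$. Thus $P$ is an inner ideal.
\end{proof}

\section{Shrinking nil inner ideals}\label{Sshrink}

\begin{Lemma}\label{Lshrink}
Let $X\ne0$ be a nil inner ideal, and let $Y$ be an inner ideal seen by $q$. Then there are commuting inner ideals $0\neq X'\subset X$ and $Y'\subset Y$ such that $q$ sees $Y'$.
\end{Lemma}
\begin{proof}
A) Suppose that $X\sim Y$. Take $x\in X\setminus\Ker Y$. By Lemma~\ref{Lsee}, there is $y\in Y$ such that $y'=U_yx$ satisfies $U_qy'\ne0$. Let $x'$ be the last nonzero power of $x$ in $X^{(y)}$. By (J2),
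$$U_{y'}U_{x'}=U_yU_xU_yU_{x'}=0.$$
Replacing $X,Y$ by $B(x'),B(y')$, we may assume from now on that
\begin{equation}\label{XXY}
[X,[X,Y]]=[Y,[Y,X]]=0.
\end{equation}

B) Let $x\in X$, $y\in Y$ and $e=[y,x]$. Then $e$ commutes with $X$ and $Y$, and $\hat x^2\hat y^2=\hat y^2\hat x^2=0$. Commuting $\hat y$ with $\hat x^3=0$ gives $\hat x^2\hat e=0$. Reordering $\hat y^2\hat x^2$ gives $\hat e^2=-2\hat x\hat y\hat e$, whence
\begin{equation}\label{Ue}
U_e=-\hat y\hat x^2\hat y=-\hat x\hat y^2\hat x.
\end{equation}
In particular, $[y,X]$ is an inner ideal commuting with $X$.

If $[X,Y]=0$, we are done. Otherwise, by~\eqref{Ue}, there are $x\in X$ and $z\in L$ with $[x,z]\notin\Ker Y$. Choose $y\in Y$ such that $y'=U_y[x,z]$ satisfies $U_qy'\ne0$. Put
$$e=[y,x],\qquad h=[y,z],\qquad y_1=[y,h]\in Y.$$
By Corollary~\ref{Cjoin}, $X+[y,X]$ lies in an inner ideal $P$. We work in $P^{(h)}$. Since $\hat y^2\hat x=\hat x\hat y^2+2\hat e\hat y$, we have
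\begin{equation}\label{xy'}
[x_1,y']=2[x_1,[e,h]]=-4\,e\bullet x_1,\qquad x_1\in X.
\end{equation}

C) Expanding $\hat y^3[z,[z,x]]=0$, we get
$$2[h,[h,e]]+[y_1,[h,x]]+[h,[y_1,x]]+[y_1,[z,e]]=0.$$
Put $e_1=[y_1,x]$. The last three terms are $-(\hat x\hat y_1+\hat e_1)h$, $-\hat e_1h$ and $-\hat e\hat y_1z$. All of them are killed by $\hat x^2$. Hence $U_xU_he=0$.

By the Shirshov--Cohn theorem, the subalgebra of $P^{(h)}$ generated by $x,e$ is special. In its associative envelope we have just shown that $xex=0$. By the Leibniz rule and~\eqref{XXY},
$$[y,x^{k+1}]=x\bullet[y,x^k]+e\bullet x^k.$$
By induction,
$$[y,x^n]=\sum_{i=0}^{n-1}x^iex^{n-1-i}=2\,e\bullet x^{n-1},\qquad n\ge2.$$
Let $x'$ be the last nonzero power of $x$. Then $e\bullet x'=0$, and $[x',y']=0$ by~\eqref{xy'}. By Lemma~\ref{Lcent}, $y'$ centralizes $X'=B(x')$. By the same lemma, every element of $X'$ centralizes $Y'=B(y')$.
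\end{proof}

\section{Associative hull of Lie algebra $L$}\label{Shull}

We want a representation of $L$, up to a central extension, in which $c_i^2=0$. Let $X\subset B(c_i)$ be an inner ideal. The operator $\hat c_i^2$ vanishes on $[X,L]$, but this space is a module only over the centralizer of $X$. We shall combine such modules for different $i$.

\begin{Lemma}\label{Lprobe}
Let $Q$ be a subalgebra generated by inner ideals, and let $R\subset\End L$ be the associative algebra generated by $\ad Q$. Let $X_1,\dots,X_r$ be pairwise commuting nonzero inner ideals centralized by $Q$. Put $\fa_j=\{u\in R\mid u\,\ad X_j=0\}$. Then there is $\pi\ne0$ in the centralizer of $Q$ such that $(\fa_1+\dots+\fa_r)^{N}\hat\pi=0$, where $N=r2^r$.
\end{Lemma}
\begin{proof}
The $\fa_j$ are ideals of $R$. By Corollary~\ref{Cjoin}, all $X_j$ lie in an inner ideal $P$ centralized by $Q$. Take $0\ne x_j\in X_j$ and put $\pi_1=x_1$. Using (J4), choose successively nonzero elements
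$$\pi_j=[x_j,[\pi_{j-1},z_j]]\in P.$$
Suppose that $u,u'\in R$ both annihilate $\hat x_j$, or both annihilate $\hat\pi_{j-1}$. Expanding the double commutator, we get $uu'\hat\pi_j=u\hat\pi_ju'=0$. Hence $\fa_j^{2^r}\hat\pi_r=0$ for all $j$. Take $\pi=\pi_r$.
\end{proof}

Let $\mathcal P$ be the set of $p\in L$ for which there is a nil inner ideal $X\ne0$ with $[p,X]=0$ and $\hat p^2\ad X=0$. This set is $G$-invariant. It contains all nil inner ideals, and the sum of any two commuting nil inner ideals.

Let $\Phi$ be the free associative algebra on the vector space $\M\xi\oplus\M\eta$, where $\xi,\eta$ are formal symbols. The group $G$ acts on $\Phi$ by automorphisms, and $L$ acts by derivations $d_p$, $p\in L$. Let $\fb$ be the ideal generated by all $d_p^3\Phi$, $p\in\mathcal P$. It is $G$-invariant, and hence $L$-invariant.

\begin{Lemma}\label{Lfaith}
Let $f\ne0$ be a Jordan element. Then $h=[U_f\xi,\eta]$ is not nilpotent modulo $\fb$.
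\end{Lemma}
\begin{proof}
Suppose that
$$h^n=\sum_{j=1}^ru_j\,d_{p_j}^3(\varphi_j)\,v_j,\qquad p_j\in\mathcal P,\quad \varphi_j\in\Phi,\quad u_j,v_j\in\Phi^1.$$
Let $X_j$ be a nil inner ideal corresponding to $p_j$. Choose a finite set $\Gamma\subset G$ containing $1$ such that $U_f\xi$ and all $u_j$, $v_j$, $\varphi_j$, $d^3_{p_j}\varphi_j$ lie in the unital subalgebra generated by $\Gamma\xi\cup\Gamma\eta$.

We apply Lemma~\ref{Lshrink} repeatedly. First we shrink the $X_j$ so that they commute pairwise. Next we take an inner ideal $Y$ seen by $f$. We shrink $Y$ and the $X_j$ so that $[gY,X_j]=0$ for all $g\in\Gamma$ and all $j$, while $f$ still sees $Y$. Take $0\ne w_0\in U_fY$ and an inner ideal $Y'$ seen by $w_0$, and treat $Y'$ in the same way. By Lemma~\ref{Lsee}(ii), there is $x\in Y$ such that $w=U_fx\notin\Ker Y'$.

Let $Q$ be generated by all $gY$ and $gY'$, $g\in\Gamma$. Let $R,\fa_j,\pi,N$ be as in Lemma~\ref{Lprobe}. For $y\in Y'$, consider the homomorphism
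$$\ev:\Phi\to\End L,\qquad \mu\xi\mapsto\ad(\mu x),\quad \mu\eta\mapsto\ad(\mu y),\qquad\mu\in\M.$$
It satisfies $\ev(d_p\varphi)=[\hat p,\ev\varphi]$. Every term of $\ev(d^3_{p_j}\varphi_j)$ contains the factor $\hat p_j^2$, and all factors commute with $\ad X_j$. So $\ev(d^3_{p_j}\varphi_j)\in\fa_j$. Therefore $s=[w,y]\in Q$ satisfies $\hat s^{nN}\hat\pi=0$.

Put $v=\hat s^{2nN}y$. Then $\hat v$ is a linear combination of the operators $\hat s^i\hat y\hat s^{2nN-i}$, so $\hat v\hat\pi=0$. By (J4), $v=0$. Thus the Jordan algebra $Y'^{(w)}$ satisfies the identity $y^{2nN+1}=0$. Since $w\notin\Ker Y'$, this contradicts (J3) and Lemma~\ref{LnoPI}.
\end{proof}

Call an inner ideal {\it small} if it lies in $gB(c_i)$ for some $g\in G$ and some $i$. Small inner ideals are nil.

\begin{Theorem}\label{Thull}
There is an associative algebra $A$ with involution, generated by skew elements with zero squares, again denoted by $c_1,\dots,c_m$, with the following properties.
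\begin{enumerate}
\item The rule $c_i\mapsto c_i$ defines an epimorphism of $F=\Lie(c_1,\dots,c_m)\subset A$ onto $L$. Its kernel $Z$ is central in $A$ and has no nonzero nilpotent elements.
\item Every element of a small inner ideal has a unique nilpotent preimage in $F$. For commuting small inner ideals $X,Y$, these preimages satisfy $XY=0$.
\end{enumerate}
\end{Theorem}
\begin{proof}
Let $\fp$ run over the $L$-invariant prime ideals of $\Phi$ containing $\fb$. In characteristic zero, the largest $L$-invariant ideal inside a prime ideal is prime~\cite[3.3.2]{Di}. So the intersection of all $\fp$ is nil modulo $\fb$. Every nonzero ideal $I$ of $L$ contains a nonzero Jordan element, since $U_{c_1}I\ne0$. By Lemma~\ref{Lfaith}, $L$ acts faithfully on $\bigoplus_\fp\Phi/\fp$.

A derivation $d$ of a prime algebra of characteristic zero with $d^3=0$ is the commutator with an element of square zero of its Martindale quotient algebra~\cite{Kh,MM}. Thus each $p\in\mathcal P$ acts as the commutator with some
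$$l_p\in\Omega=\prod_\fp Q(\Phi/\fp),\qquad l_p^2=0.$$
The centralizer of $\bigoplus_\fp\Phi/\fp$ in $\Omega$ is the centre of $\Omega$, a product of fields. So $l_p$ is the only nilpotent element inducing $d_p$, and the Lie algebra generated by the $l_{c_i}$ satisfies (i).

An element of $B(c_i)$ has a preimage of the form $l_{c_i}zl_{c_i}$ in this Lie algebra, and its square is zero. The automorphism $\exp(\lambda\hat c_i)$ lifts to conjugation by $1+\lambda l_{c_i}$. This gives the first part of (ii).

Let $x\in X$ and $y\in Y$. The element $\zeta=[l_x,l_y]$ is central, and $2l_x\zeta=[l_x^2,l_y]=0$. Hence $\zeta^2=[l_x\zeta,l_y]=0$ and $\zeta=0$. So $l_x+l_y$ is nilpotent and equals $l_{x+y}$. Taking squares, we get $l_xl_y=0$.

Finally, let $A$ be the subalgebra of $\Omega\times\Omega^{\rm op}$ generated by the elements $(l_{c_i},-l_{c_i})$, with the exchange involution.
\end{proof}

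From now on we identify elements of small inner ideals with their nilpotent preimages. If $x$ is such an element, or $x=c_i$, then
$$x^2=0,\qquad U_xz=-2xzx\quad (z\in F),\qquad B(x)=xFx.$$
The operators $\hat c_i$ and $\exp(\lambda\hat c_i)$ act on $A$. Let $\M_j$ be the span of the products of at most $j$ operators $\hat c_i$.

\section{Orthogonal subalgebras of associative hull $A$}\label{Sorth}

Inside $A$ we can control both inner ideals of Lemma~\ref{Lshrink}.

\begin{Lemma}\label{Ltwo}
Let $X,Y$ be small inner ideals seen by $a,b$, respectively, where $a,b$ lie in small inner ideals. Then there are inner ideals $X'\subset X$ and $Y'\subset Y$, seen by $a,b$, respectively, such that $X'Y'=Y'X'=0$.
\end{Lemma}
\begin{proof}
Take $a'\in aFa$ outside $\Ker X$. By Lemma~\ref{Lsee}, there is $x\in X$ such that $\tilde x=xa'x$ satisfies $a\tilde xa\ne0$. In particular, $axa\ne0$.

Suppose that $X\sim Y$. Then some element of $Y$ sees $X$, so we can also require that $\tilde x\notin\Ker Y$. Choose $y\in Y$ such that $y'=y\tilde xy$ satisfies $by'b\ne0$, and put $h=y$.

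Now suppose that $X\not\sim Y$. If $[\tilde x,Y]=0$, then $B(\tilde x)$ and $Y$ are as required, by Lemma~\ref{Lcent} and Theorem~\ref{Thull}. Otherwise, by~\eqref{Ue}, there is $z\in F$ with $[z,\tilde x]\notin\Ker Y$. Choose $y\in Y$ such that $y'=y[z,\tilde x]y$ satisfies $by'b\ne0$, and put $h=[y,z]$. Note that here $xyx=y\tilde xy=0$.

In both cases $xy'=xh\tilde xy\in xhxaA$. The elements $x_k=(xh)^kx$ are the powers of $x$ in $X^{(h)}$. So there is $k\ge0$ with $ax_ka\ne0$ and $ax_{k+1}a=0$. By nondegeneracy, there is $x'\in x_kaFax_k\subset X$ with $ax'a\ne0$. Then
$$x'y'\in A\,ax_{k+1}a\,A=0.$$
Applying the involution, we get $y'x'=0$. Take $X'=B(x')$ and $Y'=B(y')$.
\end{proof}

Suppose that we are given an integer $n$ and small inner ideals $X_\alpha,X'_\alpha$, where $\alpha=1,\dots,r$. Put $V_\alpha^j=\M_j(X_\alpha+X_\alpha')\subset F$.

A {\it block of colour $\alpha$} is a nonempty product of elements of $V_\alpha^n$. It has {\it depth $k$}, where $1\le k\le n$, if its factors lie in $V_\alpha^{n-k}$ and it splits into $k$ consecutive pieces, each having a factor from every one of $B(c_1),\dots,B(c_m)$. A block of depth $k$ also has every smaller depth. Let $A_\alpha$ be the span of the blocks of colour $\alpha$.

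Let $a$ be a block of colour $\alpha$ and depth 1. Write $a=utv$ with $t\in B(c_i)$. Since $c_it=0$, we have $c_ia=[c_i,u]tv$. Together with the symmetric computation, this gives
\begin{equation}\label{absorb}
c_ia,\ ac_i\in A_\alpha,\qquad i=1,\dots,m.
\end{equation}

\begin{Lemma}\label{Lfam}
For any $r,k$ we can choose $n$ and $X_\alpha,X'_\alpha$ so that
\begin{enumerate}
\item $A_\alpha A_\beta=0$ for $\alpha\ne\beta$;
\item for every $\alpha$, some block of colour $\alpha$ and depth $k$ lies in $F\setminus Z$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By Lemma~\ref{Lsee}(iii), there are $g_1,\dots,g_m\in G$ such that $S=U_{c_m}g_m\cdots U_{c_1}g_1$ does not annihilate $B(c_1)$. Put
$$S_i=g_iU_{c_{i-1}}g_{i-1}\cdots U_{c_1}g_1,\qquad T_i=U_{c_i}g_{i+1}^{-1}U_{c_{i+1}}\cdots g_m^{-1}U_{c_m}.$$
Call a pair of small inner ideals $(X,X')$ {\it linked} if $X\sim SX'$. Linked pairs exist. By Lemma~\ref{Lsee}(i), for each $i$ the condition is equivalent to $T_iX\sim S_iX'$.

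Let $G_0$ be the set of all products $\exp(\lambda_1\hat c_{i_1})\cdots\exp(\lambda_s\hat c_{i_s})$, where the sequence of indices is fixed and so long that all $S_i$ lie in the span of $G_0$. Choose $j$ such that $\M_j$ contains $G_0$ and all $T_i$. Put $n=j+k$. By interpolation, $\M_n$ lies in the span of a finite set $\Gamma$ of products of exponentials.

Start with $r$ linked pairs. Apply Lemma~\ref{Ltwo} successively to all $gY$ and $g'Y'$, where $g,g'\in\Gamma$ and $Y,Y'$ are members of different pairs. Each pair $(X,X')$ can be kept linked. Indeed, when shrinking $X$ we keep it seen by an element of $SX'$, and when shrinking $X'$ we keep it seen by an element of $g_1^{-1}T_1X$. We obtain (i).

Consider one of the resulting pairs, and put $Y_i=T_iX\subset B(c_i)$. For each $i$, the condition $Y_i\sim gX'$ on $g\in G_0$ holds on a nonempty Zariski open set of parameters. So some $Y_0=gX'$ satisfies $Y_0\sim Y_i$ for all $i$. All of $Y_0,\dots,Y_m$ lie in $\M_j(X+X')$.

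If $Y\sim Y'$ and $w\notin\Ker Y$, then by Lemma~\ref{Lsee}(iv) there is $y\in Y$ with $ywy\notin\Ker Y'$. Start with $w\in Y_1\setminus\Ker Y_0$ and apply this along the periodic sequence $Y_0,Y_1,Y_0,Y_2,\dots,Y_0,Y_m,\dots$. After $k$ periods we obtain the block required in (ii).
\end{proof}

We fix these data for $r=2m+2$ and $k=3m+2$.

For $u\in A$ put $\{u\}=u-u^*$, and write $u\equiv v$ if $\{u-v\}\in F$. For $f\in F$ we have $[f,\{u\}]=\{[f,u]\}$. So commutation with $f$ preserves $\equiv$. Elements of $A_\alpha A^1A_\beta$ are said to have {\it ends} $(\alpha,\beta)$.

A {\it chain of length $\ell\ge1$} is a product $a_0z_1a_1\cdots z_\ell a_\ell$, where $z_i\in F$ and the $a_i$ are blocks of pairwise distinct colours. It has depth $s$ if all its blocks do.

\begin{Lemma}\label{Lchain}
Let $u\equiv0$ have ends $(\alpha,\beta)$, where $\alpha\ne\beta$.
\begin{enumerate}
\item $au\equiv ub\equiv0$ for $a\in A_\alpha$ and $b\in A_\beta$.
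\item Let $v\equiv0$ have ends $(\beta,\gamma)$, where $\gamma\ne\beta$. Then $uv\equiv vu$. In particular, $uv\equiv0$ if $\gamma\ne\alpha$.
\item Every chain of length 1, and every chain of depth 2, is congruent to $0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We have $[f,u]=fu$ for $f\in V_\alpha^n$, and $[u,f]=uf$ for $f\in V^n_\beta$. This gives (i). In (ii), $u^*v=vu^*=0$, so $[\{u\},v]=uv-vu$.

For $f\in V_\alpha^n$, $f'\in V_\beta^n$ and $z\in F$, we have $\{fzf'\}=-[f,[f',z]]\in F$. By (i), this settles chains of length 1. For a longer chain, split each interior block into two and use (ii).
\end{proof}

\section{Lie algebra $F$ contains the commutators of an ideal}\label{Sideal}

Let $C\subset\{c_1,\dots,c_m\}$ and $t\in A$. Consider a formal word $w$ in the alphabet $C$. Its {\it cuts} are the elements $utv\in A$, where $w=vu$ and $u,v$ may be empty. We call $t$ {\it $C$-good} if, for every word $w$ in $C$, all cuts of $w$ are congruent.

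The next lemma is close in spirit to the finite generation of $[A,A]$ for algebras generated by nilpotent elements~\cite{AA}.

\begin{Lemma}\label{Lcut}
Suppose that $[c,wt]\equiv0$ for every $c\in C$ and every word $w$ in $C\setminus\{c\}$. Then $t$ is $C$-good.
\end{Lemma}
\begin{proof}
We use induction on the length of a word. Two neighbouring cuts, separated by a letter $c$, differ by $[c,\rho]$. Here $\rho$ is a cut of the word $w'$ obtained by deleting this letter. By induction, we may replace $\rho$ by any cut of $w'$. If $c$ does not occur in $w'$, take $\rho=w't$ and use the hypothesis.

Otherwise, cut $w'$ just before an occurrence of $c$. Then $\rho=c\rho'$, where $\rho'$ is a cut of the word $w''$ obtained by deleting this occurrence too. Since $c^2=0$,
$$[c,\rho]=-c\rho'c=\tfrac12[c,[c,\rho']].$$
Again we may replace $\rho'$ by any cut of $w''$. If $c$ occurs in $w''$, choose a cut beginning with $c$, so that $c\rho'c=0$. If not, choose $\rho'=w''t$ and use the hypothesis.
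\end{proof}

\begin{Lemma}\label{Lgood}
Let $|C|=s$. Every chain $t$ of length at least $2s+1$ and depth $3s+2$ is $C$-good.
\end{Lemma}
\begin{proof}
We use induction on $s$, the case $s=0$ being trivial. Let $c\in C$, and let $w$ be a word in $C'=C\setminus\{c\}$. By Lemma~\ref{Lcut}, it suffices to show that $[c,wt]\equiv0$. For empty $w$ this follows from $t\equiv0$. So let $c'$ be the first letter of $w$.

Let $\alpha,\beta,\gamma$ be the colours of the last three blocks of $t$. Split each of the blocks of colours $\alpha$ and $\beta$ into a block of depth $3s-1$ ending in a factor from $B(c')$, followed by a block of depth 2. This gives
$$t=t_0t_1t_2,$$
where $t_0$ is a chain with last colour $\alpha$, and $t_1,t_2$ are chains of length 1 and depth 2 with ends $(\alpha,\beta)$ and $(\beta,\gamma)$.

By induction, $t_0$ and $t_0t_1$ are $C'$-good. Since $B(c')c'=0$,
\begin{equation}\label{rows}
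wt_0\equiv t_0w=0,\qquad wt_0t_1\equiv t_0t_1w=0.
\end{equation}
Commuting the first congruence with elements of $V_\beta^n$ or $V_\gamma^n$, we get
\begin{equation}\label{corner}
bwt_0\equiv0,\qquad b\in A_\beta\cup A_\gamma.
\end{equation}

Write $t_2^*=t'b$, where $b\in A_\beta$ and $t'$ is a chain of length 1. The elements $t'$, $bwt_0$, $t_1$ have ends $(\gamma,\beta)$, $(\beta,\alpha)$, $(\alpha,\beta)$. Applying Lemma~\ref{Lchain}(ii) twice, we get $t_2^*wt_0t_1\equiv0$. Now commute the second congruence of~\eqref{rows} with $\{t_2\}\in F$. Since $t_1t_2^*=0$, we obtain
$$wt\equiv ut_1,\qquad\text{where }u=t_2wt_0.$$

Write $t_2=t''b'$, where $b'\in A_\gamma$ and $t''$ is a chain of length 1. By~\eqref{absorb}, $ct''$ and $t_1c$ are linear combinations of chains of length 1. By~\eqref{corner} and Lemma~\ref{Lchain}, the elements $u$ and $cu$, with ends $(\beta,\alpha)$, are congruent to $0$. So are $t_1$ and $t_1c$, with ends $(\alpha,\beta)$. By Lemma~\ref{Lchain}(ii),
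$$[c,wt]\equiv(cu)t_1-u(t_1c)\equiv t_1(cu)-(t_1c)u=0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tstr}]
Claim (i) is contained in Theorem~\ref{Thull}. Let $T_0=T_0^*$ be the ideal of $A$ generated by the chains of length $2m+1$ and depth $3m+2$. By Lemma~\ref{Lgood},
\begin{equation}\label{big}
\{[u,v]\}\in F,\qquad u\in A,\ v\in T_0.
\end{equation}
Let $a_1,\dots,a_r$ be the blocks of Lemma~\ref{Lfam}(ii), and put $p_1=a_1$. By (J4), we can successively choose $z_j\in F$ so that
$$p_j=[p_{j-1},[z_j,a_j]]=p_{j-1}z_ja_j+a_jz_jp_{j-1}\notin Z.$$
Then $p_r\in T_0\cap F$. So $T_0\cap F\not\subset Z$.

Put $c=c_1$ and $T=T_0cT_0cT_0$. Since $L$ is prime, the ideal $F\cap T_0\cap A^1cA^1$ of $F$ has a nonzero image in $L$. So does its fifth Lie power, which lies in $T$. Hence $T\cap F\not\subset Z$. By primeness and~\eqref{big}, $[\Sk T,\Sk T]$ lies in $F$ and does not lie in $Z$.

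It remains to show that $T$ is radical. For $u,v\in T_0$ we have $c\{ucv\}c=c\{[u,cv]\}c$. By~\eqref{big},
\begin{equation}\label{local}
c\,\Sk(T_0cT_0)\,c\subset cFc.
\end{equation}
For $f\in F$, the elements $(cf)^jc$ are the powers of $c$ in the sense of (J2), so $cf$ is nilpotent. By~\eqref{local}, $cs$ is nilpotent for all $s\in\Sk(T_0cT_0)$. For $x\in T_0cT_0$ we have
$$(1+cx^*)(1-cx)=1-cs,\qquad s=x-x^*+x^*cx\in\Sk(T_0cT_0),$$
and similarly in the opposite order. So the right ideal $cT_0cT_0$ is quasi-regular, and $T$ lies in the Jacobson radical of $A$.
\end{proof}

\section{Growth, non-simplicity, and just infinite nil Lie algebras}\label{Sappl}

\begin{Lemma}\label{Lquad}
Let $L$ be as in Theorem~\ref{Tstr}, and suppose that it has no nonzero locally nilpotent ideals. Then its growth is at least quadratic.
\end{Lemma}
\begin{proof}
We keep the notation above. Let $E$ be the space $T_0cT_0$ with the product $x\cdot y=xcy$, taken modulo the ideal $\{x\mid cxc=0\}$. It has the involution $x^\sharp=-x^*$. By~\eqref{local}, the Jordan algebra $H(E)$ embeds in $L_c$, and it is nil.

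Suppose that $E$ is locally nilpotent. Then so is the right ideal $cT_0cT_0$. Hence $T$ lies in the Levitzki radical, and the image of $T\cap F$ is a nonzero locally nilpotent ideal of $L$, a contradiction.

So $E$ has a finitely generated $\sharp$-invariant subalgebra which is not nilpotent. Let $E_1\ne0$ be its quotient by the prime radical, and let $x_1,\dots,x_s$ be a $\sharp$-invariant generating set. Since $H(E_1)$ is nil, $E_1$ is Jacobson radical, as above. Finitely generated semiprime PI algebras are semiprimitive, so $E_1$ is not PI. Algebras of at most linear growth are PI~\cite{SSW}. By Bergman's theorem~\cite{KL}, the growth of $E_1$ is at least quadratic.

The linear map
$$E_1\to H(E_1)^{s+1},\qquad w\mapsto(w+w^\sharp,\ wx_1+x_1^\sharp w^\sharp,\ \dots,\ wx_s+x_s^\sharp w^\sharp)$$
is injective. Indeed, an element $w$ of its kernel satisfies $w^\sharp=-w$ and $wx_i=x_i^\sharp w$. Then $w^2$ is symmetric, so $w$ is nilpotent. Also $wE_1=E_1w$. Hence $w=0$ by semiprimeness.

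By Osborn's theorem (see~\cite{He}), the symmetric elements of a finitely generated algebra with involution form a finitely generated Jordan algebra. For a free algebra with involution, the generators can be chosen homogeneous. Hence there is a finite subset of $H(E_1)$ such that $w+w^\sharp$ is a Jordan polynomial of degree at most $n$ in this subset, for every word $w$ of length at most $n$.

Consequently, a finitely generated subalgebra of $L_c$ has at least quadratic growth. Its monomials of degree $n$ are images of commutators of length $2n-1$ in finitely many elements of $L$. The lemma follows.
\end{proof}

Call a non-nilpotent Lie algebra {\it critical} if all its proper quotients are nilpotent. By Zorn's lemma, every finitely generated non-nilpotent Lie algebra has a critical quotient. The following reduction is standard.

\begin{Lemma}\label{Lcrit}
Let $L$ be a critical Lie algebra generated by a finite set, all commutators in which are $\ad$-nilpotent.
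\begin{enumerate}
\item $L$ is strongly prime. Its nonzero ideals are finitely generated, of finite codimension, and not nilpotent.
\item A nonzero ideal of an ideal of $L$ contains a nonzero ideal of $L$.
\item Some nonzero commutator $a$ is a Jordan element. If $B(a)$ is nil, then the ideal $N$ generated by $B(a)$ satisfies the hypotheses of Theorem~\ref{Tstr} and Lemma~\ref{Lquad}.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) A nonzero ideal contains some term $L^k$ of the lower central series. If an algebra $H=H_1+Kx$ is finitely generated, $H_1$ is an ideal and $x$ is $\ad$-nilpotent, then $H_1$ is finitely generated. Removing commutators one at a time, we see that $L^k$ is finitely generated. If $L^k$ were nilpotent, then $L$ would be finite dimensional, and hence nilpotent by the Engel--Jacobson theorem. In particular, $L$ is prime.

Exponentials of the generators are automorphisms. So a subspace invariant under all automorphisms is an ideal. Thus the elements $x$ with $U_x=0$ span an ideal. It is locally nilpotent by the Kostrikin--Zelmanov theorem~\cite{KZ}, and hence zero.

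(ii) Let $I\ne0$ be an ideal of an ideal $N$. Choose a basis $x_1,\dots,x_s$ of $L$ modulo $N$ with $\hat x_i^\nu=0$, and let $n>s\nu$. By (J4), $I^n\ne0$. The ideal of $L$ generated by $I^n$ is $\sum\hat x_1^{k_1}\cdots\hat x_s^{k_s}I^n$, where $k_i<\nu$. It lies in $I$ by the Leibniz rule.

(iii) By Kostrikin's lemma~\cite{Ko}, $\hat x^n=0$ with $n\ge4$ implies $(\ad(\hat x^{n-1}y))^{n-1}=0$ for all $y$. Repeated application gives $a$. The ideal $N$ is spanned by the images of $B(a)$ under automorphisms, and it is finitely generated. It remains to use (J4), (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tgap}]
We may assume that $L$ is critical. Take $a$ as in Lemma~\ref{Lcrit}. If $B(a)$ is nil, then $N$, and hence $L$, has at least quadratic growth by Lemma~\ref{Lquad}. This proves (i). It also proves (ii) when $L_a$ is locally nilpotent, because then all homotopes of $L_a$ are nil, and $B(a)$ is nil by (J3).

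Otherwise, the images of finitely many commutators generate a non-nilpotent subalgebra of $L_a$. The McCrimmon radical is locally nilpotent~\cite{Ze82}, so this subalgebra has a strongly prime quotient $J\ne0$. The algebra $J$ is spanned by images of commutators $z$. These images are nilpotent, since $[z,a]$ is $\ad$-nilpotent.

Suppose that $\GKdim L<2$. Then $\GKdim J<2$. By Martinez and Zelmanov~\cite{MZ96}, a finitely generated semiprime Jordan algebra of Gelfand--Kirillov dimension less than 2 is a finite module over its centre. Localizing, we obtain a unital Jordan algebra, finite dimensional over a field of characteristic zero and spanned by nilpotent elements. The trace of multiplication vanishes on nilpotent elements but not on the unit, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tnak}]
Suppose that $L=[L,L]$. Passing to the quotient by a maximal ideal, we may assume that $L$ is simple. Then $N=L$ in Lemma~\ref{Lcrit}, and Theorem~\ref{Tstr} applies.

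By simplicity, $F=(T\cap F)+Z=F'+Z$, where $F'=[F,F]$. So $F'\subset T$ and $F'=[F',F']$. Choose $f_i\in F'\cap(c_i+Z)$. These elements generate $F'$. Hence
$$I=A^1F'=\sum_{i=1}^mA^1f_i$$
is a nonzero finitely generated left ideal of $A^1$ with $TI=I$. This contradicts Nakayama's lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cji}]
By Engel's theorem, $L$ is critical. If $\bigcap_kL^k$ were nonzero, it would be the least nonzero ideal. It would be perfect and finitely generated by Lemma~\ref{Lcrit}, contrary to Theorem~\ref{Tnak}.

Apply Theorem~\ref{Tstr} to the ideal $N=F/Z$ of Lemma~\ref{Lcrit}. We have to make $T$ invariant under $L$.

The algebra $L$ acts by commutation on the multiplication algebra $\M$ of $N$. Let $W$ be the free left $\M$-module $\M\xi\oplus\M\eta$ of Section~\ref{Shull}. The group $\tilde G$ generated by all $\exp\hat x$, $x\in L$, acts on $W$ by conjugating the coefficients, and hence on $\Phi$. This action takes $d_p$ to $d_{gp}$ under conjugation. It preserves $\fb$ and permutes the primes $\fp$. So it extends to $\Omega$ and takes $l_p$ to $l_{gp}$.

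Each $gc_i$ lies in an inner ideal of $N$, so $l_{gc_i}$ differs from an element of $\Lie(l_{c_1},\dots,l_{c_m})$ by a central element. Adjoin to $A$ all the elements $(l_{gc_i},-l_{gc_i})$. We obtain a $\tilde G$-invariant algebra $\tilde A$, generated by $A$ and central elements, and a $\tilde G$-invariant central extension $\tilde F\supset F$ of $N$. In particular, $F'=[F,F]=[\tilde F,\tilde F]$ is $\tilde G$-invariant. So is the associative subalgebra $A'\subset A$ generated by $F'$.

Choose a nonzero ideal $I$ of $L$ inside the image of $T\cap F$, using Lemma~\ref{Lcrit}(ii). Let $I'\subset T\cap F'$ be the derived algebra of its preimage in $\tilde F$, and let $T'$ be the ideal of $A'$ generated by $I'$. Then $T'\subset T$ is invariant under $*$ and $\tilde G$.

We claim that $A'$ is radical. Its image in $A/T$ is generated by the image of $F'$. The algebra $A^1/T$ is a quotient of the enveloping algebra of a finite dimensional nilpotent Lie algebra. Its prime ideals are completely prime~\cite[3.7.2]{Di}, so they contain all $c_i$, and $A/T$ is nilpotent. Thus $A$ is radical. To stay inside $A$, enlarge $T'$ to the least subalgebra $T''\subset T$ which contains it and is closed under quasi-inverses. Only this closure is needed below, so the claim for $A'$ itself may be dropped: $T''$ is radical by construction, and it is invariant under $*$ and $\tilde G$ by uniqueness of quasi-inverses in $\tilde A$.

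The Lie algebra $[\Sk T'',\Sk T'']$ lies in $F$, contains $[I',I']$, and is $\tilde G$-invariant. Its image is therefore a nonzero ideal of $L$, and it has finite codimension.
\end{proof}

\begin{Remark}\label{Rsharp}
The bound in Theorem~\ref{Tgap}(ii) is attained. Consider the monomial algebra whose basis consists of the nonempty factors of a Sturmian word of irrational slope $\theta$. There are $n+1$ factors of length $n$. A factor of multidegree $(i,j)$ satisfies $|j-\theta(i+j)|<1$, so all $\Z^2$-homogeneous elements are nilpotent. The Lie algebra generated by the two letters has at most quadratic growth. It is not nilpotent, since otherwise the monomial algebra would be finite dimensional by the PBW theorem.
\end{Remark}

\begin{Remark}
Our proofs need a nonzero $\ad$-nilpotent element. We do not know whether Theorems~\ref{Tgap} and~\ref{Tnak} remain true when the operators $\ad x$ are only locally nilpotent. Nor do we know whether Theorem~\ref{Tnak} holds in positive characteristic.
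\end{Remark}

\end{document}
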